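\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\numberwithin{equation}{section}

\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\newcommand{\on}{\operatorname}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fz}{\mathfrak z}
\newcommand{\hh}{\widehat{\mathfrak h}}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\be}{\mathbf e}
\newcommand{\sB}{\mathsf B}
\newcommand{\sM}{\mathsf M}
\newcommand{\CF}{\mathcal F}
\newcommand{\CO}{\mathcal O}
\newcommand{\BV}{\mathbb V}
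\newcommand{\Whit}{\on{Whit}}
\newcommand{\Dmod}{\on{D-mod}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Vect}{\on{Vect}}
\newcommand{\hgt}{\on{ht}}
\newcommand{\wt}{\on{wt}}

\begin{document}

\title{The commutativity of the bi-Whittaker category of a loop group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction}

\ssec{Multiplicity one}

\sssec{}
Let $G$ be a split reductive group, $N$ a maximal unipotent subgroup, and $\mathbf K$ a non-Archimedean local field. Fix a non-degenerate character $\chi$ of $N(\mathbf K)$. An irreducible smooth representation of $G(\mathbf K)$ has at most one Whittaker model.

The proof, due to Gelfand--Kazhdan \cite{GK} and Shalika \cite{Sh}, uses an anti-involution $\tau$ of $G$ that preserves $N$ and $\chi$. Its main step is that $\tau$ fixes every distribution on $G(\mathbf K)$ that transforms by $\chi$ on both sides. Since $\tau$ reverses products, the Hecke algebra of $(N(\mathbf K),\chi)$ is commutative.

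\sssec{}
In the geometric theory, a representation is a DG category $\bC$ with an action of the loop group $\fL(G)$. By \cite{Ra} and \cite{Ga}, the $(\fL(N),\chi)$-invariants and coinvariants of $\bC$ agree, so $\bC$ has an unambiguous Whittaker model $\Whit(\bC)$. The endomorphisms of the functor $\Whit$ form a monoidal category, the \emph{bi-Whittaker category}
$$\bB:=\Dmod\bigl((\fL(N),\chi)\backslash \fL(G)/(\fL(N),\chi)\bigr).$$

\sssec{The role of $\bB$ in the local Langlands program}
The generic part of the local geometric Langlands conjecture predicts a monoidal equivalence
\begin{equation}\label{e:conj}
\bB\simeq \on{QCoh}\bigl(\on{LS}_{\check G}(\mathcal D^\times)\bigr),
\end{equation}
where $\on{LS}_{\check G}(\mathcal D^\times)$ is the stack of $\check G$-local systems on the punctured disc. See \cite[Sect.~1.6]{Be} and the introduction to \cite{CFGY}.

The product on the right is commutative. So the conjecture requires convolution of bi-Whittaker sheaves to be commutative, which is the geometric counterpart of the uniqueness of Whittaker models. We prove this for all reductive groups, with no restriction on the ramification.

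\ssec{The main theorem}

\sssec{}
Let $G$ be a connected reductive group over $\mathbb C$.

\begin{mainthm}\label{t:main}
The autoequivalence of $\bB$ induced by the Gelfand--Kazhdan anti-involution $\tau$ is isomorphic to the identity functor.
\end{mainthm}

Write $\circledast$ for the product on $\bB$. Let $I^n\subset\fL(G)$, $n\geq1$, be Raskin's pro-unipotent approximations to $\fL(N)$; see Sect.~\ref{ss:Whit}.

\begin{maincor}\label{c:main}\hfill

\noindent{\em(a)} The identity functor of $\bB$ lifts to a monoidal equivalence $\bB\simeq\bB^{\on{rev}}$. The resulting functorial isomorphisms
$$c_{a,b}:a\circledast b\overset{\sim}\longrightarrow b\circledast a$$
satisfy $c_{b,a}\circ c_{a,b}\simeq\on{id}$.

\noindent{\em(b)} For every $n\geq 1$, there is a functorial isomorphism $\CF_1\star\CF_2\simeq\CF_2\star\CF_1$ for objects of $\Dmod(\fL(G))$ that are $(I^n,\chi)$-equivariant on both sides.
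\end{maincor}

\sssec{Earlier work}
For the finite-dimensional group $G$, the bi-Whittaker category was described by Ginzburg \cite{Gi} and Lonergan \cite{Lo}, and Ben-Zvi and Gunningham \cite{BG} showed that it is symmetric monoidal. See also \cite{BD,GG}, and \cite{RD}, which geometrizes an argument for finite groups of Lie type.

For loop groups, the case of a torus is clear. For non-abelian $G$, the results we know of concern tame ramification: unipotent monodromy in \cite{Bez,CD}, and arbitrary monodromy in the Betti setting in \cite{DT}. Corollary~\ref{c:main} also covers the part of $\bB$ that should correspond to irregular local systems, of arbitrary slope.

\sssec{What is not proved}
We do not construct the equivalence \eqref{e:conj}. Nor do we prove the hexagon axiom for $c$, so we do not obtain a symmetric monoidal structure. What Corollary~\ref{c:main}(a) gives on the homotopy category is a coboundary structure in the sense of Drinfeld. Our method is specific to D-modules.

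\ssec{Outline of the argument}

\sssec{}
The classical proof checks that $\tau$ preserves each double coset that can support a bi-equivariant distribution. For sheaves, such an analysis treats one stratum at a time and says nothing about the extensions between strata. The same difficulty arises in \cite{Ga}, where it is handled by the Ran space. Here we use the center of the affine Kac--Moody algebra at the critical level.

\sssec{}
Take a bi-Whittaker D-module, form its global sections, and apply Drinfeld--Sokolov reduction on both sides. The result is a module over the Feigin--Frenkel center, that is, a sheaf on the space of opers for the dual group. It also carries fields $\Delta_\lambda(z)$, which come from the $N\times N$-invariant functions on $G$.

Our key result, Theorem~\ref{t:opers}, is that this construction is fully faithful on abelian categories. The center and the functions $\Delta_\lambda$ are fixed by $\tau$, so $\tau$ acts trivially on the abelian category.

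\sssec{}
We then show that $\bB$ is the ind-completion of the bounded derived category of this abelian category (Theorem~\ref{t:heart}). Hence $\tau$ acts trivially on $\bB$. No exactness property of convolution is needed.

\ssec{Structure of the paper}
Sect.~\ref{s:prelim} contains the definitions and states the results that we quote. Sect.~\ref{s:opers} proves the full faithfulness theorem. Sect.~\ref{s:heart} recovers $\bB$ from its heart. Sect.~\ref{s:proof} deduces Theorem~\ref{t:main} and Corollary~\ref{c:main}.

\ssec{Conventions}
We work over $\mathbb C$, and follow \cite{Ga} regarding DG categories, sheaves on $\fL(G)$ and group actions. The subcategory of compact objects of $\bC$ is denoted $\bC^c$. Modules over affine algebras and vertex algebras are smooth, with no grading assumed.

\section{Preliminaries}\label{s:prelim}

This section defines $\bB$ and $\tau$, and records the known results on which the proof relies.

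\ssec{Whittaker models}\label{ss:Whit}

\sssec{}
Let $H$ be a pinned reductive group with maximal unipotent subgroup $N_H$. We call an eigenvalue of $\check\rho$ a \emph{height}, and write $\fh=\bigoplus_j\fh_j$ for the grading by height. Put $\fn=\bigoplus_{j>0}\fh_j$ and $\fb^-=\bigoplus_{j\leq0}\fh_j$.

Let $\chi_0\in\fh^*$ take the value $1$ on the simple root vectors and vanish on $\fh_j$ for $j\neq1$. Define a functional on $\fh(\!(t)\!)$ by $\chi(xt^k)=\delta_{k,-1}\chi_0(x)$.

For $n\geq1$, let $I^n_H\subset\fL(H)$ be the pro-unipotent subgroup whose Lie algebra is topologically spanned by the $xt^k$, $x\in\fh_j$, with
\begin{equation}\label{e:In}
k+nj\geq0\ \text{ if } j>0,\qquad k+nj\geq n\ \text{ if } j\leq0.
\end{equation}
The functional $\chi$ defines characters of $\fL(N_H)$ and of each $I^n_H$. For $H=G$ we drop the subscript.

\sssec{}
Let $\be_H\in\Dmod(\fL(H))$ be the kernel of the renormalized $(\fL(N_H),\chi)$-averaging of \cite[Sect.~3.4]{Ga}. It is the dualizing sheaf of $\fL(N_H)$, normalized by the arc group $\fL^+(N_H)$ and twisted by $\chi$. For a category $\bC$ acted on by $\fL(H)$, put
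$$q:\bC\to\Whit(\bC):=\bC^{\fL(N_H),\chi},\qquad q(c)=\be_H\star c.$$

\begin{thm}[{\cite[Sect.~2]{Ra}; for (a) see also \cite[Sect.~7.3]{Ga}}]\label{t:Raskin}\hfill

\noindent{\em(a)} The functor $q$ identifies $\Whit(\bC)$ with the coinvariants $\bC_{\fL(N_H),\chi}$. In particular, $q$ is a quotient functor.

\noindent{\em(b)} For $n\geq1$, the restriction of $q$ to $\bC^{I^n_H,\chi}$ is fully faithful and preserves compactness. The essential images increase with $n$ and generate $\Whit(\bC)$.
\end{thm}

\ssec{The anti-involution and the bi-Whittaker category}

\sssec{}
Let $e_i,f_i$ be Chevalley generators of $\fg$, and let $i\mapsto i^*$ be the involution of the Dynkin diagram given by $-w_0$. Define $\tau$ to be the anti-automorphism of $G$ that acts on the maximal torus $T$ by $w_0$, and satisfies $\tau(e_i)=e_{i^*}$ and $\tau(f_i)=f_{i^*}$.

It is an involution, and it preserves $N$, $\chi$ and the groups $I^n$. The map $\theta(g)=\tau(g)^{-1}$ is an involutive automorphism of $G$.

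\begin{lem}\label{l:minors}
Every function on $G$ that is left and right $N$-invariant is fixed by $\tau$.
\end{lem}

\begin{proof}
Put $\dot s_i=\exp(e_i)\exp(-f_i)\exp(e_i)$, so that $\tau(\dot s_i)=\dot s_{i^*}$. The $\dot s_i$ satisfy the braid relations, and reversing a reduced word for $w_0$ and applying $*$ gives another reduced word for $w_0$. Hence $\tau(\dot w_0)=\dot w_0$.

For $h\in T$ we get $\tau(h\dot w_0)=\dot w_0\,w_0(h)=h\dot w_0$. The lemma follows because $NT\dot w_0N$ is dense in $G$.
\end{proof}

\sssec{}
From now on $H=G\times G$, acting on $G$ by
$$(g_1,g_2)\cdot g=g_1\,g\,\tau(g_2).$$
The map $\tau:G\to G$ intertwines this action with its twist by the involution $\sigma$ of $H$ that exchanges the factors.

Write $\CO(G)=\bigoplus_\lambda E_\lambda$ for the decomposition into irreducible $H$-modules, and choose highest weight vectors $\Delta_\lambda\in E_\lambda$. By Lemma~\ref{l:minors}, they are fixed by $\tau$.

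\sssec{}\label{sss:B}
We set $\bB=\Whit(\Dmod(\fL(G)))$, formed with respect to the action of $\fL(H)$. With $\be=\be_G$, we have $\tau(\be)\simeq\be$ and $q(\CF)=\be\star\CF\star\be$.

The kernel of $q$ is a two-sided ideal for the associative product $(\CF_1,\CF_2)\mapsto\CF_1\star\be\star\CF_2$. By Theorem~\ref{t:Raskin}(a), this product descends to $\bB$:
$$q(\CF_1)\circledast q(\CF_2)=q(\CF_1\star\be\star\CF_2).$$
Its unit is $\be$. This is the monoidal structure of the Introduction, with $q(\CF)$ acting on Whittaker models by $c\mapsto\be\star\CF\star c$.

Since $\tau$ reverses $\star$ and fixes $\be$, it induces an involutive monoidal equivalence $\tau:\bB\to\bB^{\on{rev}}$, with $\tau\circ q\simeq q\circ\tau$.

\ssec{Chiral differential operators}

\sssec{}
Let $\hh$ be the affine algebra of $\fh$ at the critical level. Let $V(\fg)$ be the critical affine vertex algebra of $\fg$, and let $\fz\subset V(\fg)$ be its center. The center of $V(\fh)=V(\fg)\otimes V(\fg)$ is $\fz\otimes\fz$.

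Let $\fD$ be the vertex algebra of chiral differential operators on $G$ at the critical level \cite{AG}. Left and right translations give commuting embeddings $\mathfrak l,\mathfrak r:V(\fg)\to\fD$. The vertex algebra $\fD$ is generated by their images and by $\CO(G)$.

We map $V(\fh)$ to $\fD$ by $(\mathfrak l,\mathfrak r\circ\theta)$. Then
\begin{equation}\label{e:primary}
[xt^k,a(z)]=z^k\,(xa)(z),\qquad x\in\fh,\ a\in\CO(G).
\end{equation}

Inversion on $G$ induces an involution of $\fD$ that exchanges $\mathfrak l$ and $\mathfrak r$. Composing it with $\theta$, we obtain an involution $\tau$ of $\fD$. It acts on $\CO(G)$ by pullback along $\tau$ and is compatible with $\sigma$ on $V(\fh)$.

\begin{thm}[{\cite[Sect.~5]{FG1}}]\label{t:center}
The maps $\mathfrak l$ and $\mathfrak r\circ\theta$ agree on $\fz$. Thus $\fz\otimes\fz$ maps to $\fD$ through a single copy of $\fz$, which $\tau$ fixes pointwise.
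\end{thm}

This result and Theorem~\ref{t:Weyl} below are stated in the references for simple $\fg$. Both are immediate for abelian $\fg$, and the reductive case follows by taking products.

\sssec{}
We identify D-modules on $\fL(G)$ with critically twisted ones by means of the square root of the determinant line bundle. The square root is unique on each connected component of the affine Grassmannian, so this identification is compatible with $\tau$.

For a congruence subgroup $K$, the $*$-pullback $\Dmod(\fL(G)/K)\to\Dmod(\fL(G))$ is fully faithful. We give $\Dmod(\fL(G))$ the t-structure for which these functors, shifted by $\dim(\fL^+(G)/K)$, are t-exact. By a \emph{coherent D-module} we mean a compact object that lies in the heart.

There is a t-exact global sections functor
$$\Gamma:\Dmod(\fL(G))\to\hh\on{-mod},$$
equivariant for $\fL(N_H)$ and for the groups $I^n_H$.

\begin{thm}[{\cite[Appendix]{AG}, \cite[Sect.~21]{FG2}}]\label{t:CDO}
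The functor $\Gamma$ lifts to an exact fully faithful functor from coherent D-modules on $\fL(G)$ to $\fD$-modules. This lift is compatible with inversion and with automorphisms of $G$.
\end{thm}

In particular, $\tau$ is t-exact, and for coherent $\CF$ there is a functorial isomorphism of $\fD$-modules
\begin{equation}\label{e:Gamma tau}
\Gamma(\tau\CF)\simeq\tau^*\Gamma(\CF).
\end{equation}
Here $\tau^*M$ is the space $M$ with $u\in\fD$ acting as $\tau(u)$.

\ssec{Drinfeld--Sokolov reduction}

\sssec{}
Let $\Lambda$ be the fermionic ghost system of $\fn$, with vacuum $|0\rangle$; see \cite[Ch.~15]{FBZ}. It has fields
$$b_\alpha(z)=\sum b_{\alpha,k}z^{-k-1},\qquad c^\alpha(z)=\sum c^\alpha_kz^{-k},$$
indexed by the positive roots of $H$. They satisfy $[b_{\alpha,k},c^\beta_l]_+=\delta_{\alpha\beta}\delta_{k+l,0}$.

For an $\hh$-module $M$, put $C(M)=M\otimes\Lambda$, with differential $d=d_0+d_1$. Here $d_0$ is the semi-infinite differential of $\fn(\!(t)\!)$, and $d_1=-\sum_{\alpha\text{ simple}}c^\alpha_1$. This construction defines an $(\fL(N_H),\chi)$-invariant functor $\Psi:\hh\on{-mod}\to\Vect$.

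We write $\mathsf H(M)$ for the total cohomology of $C(M)$. If $M$ is a $\fD$-module, then $C(M)$ is a module over the DG vertex algebra $C(\fD)$. So $\mathsf H(M)$ is a module over $H^0(C(\fD))$, which is Arakawa's chiral universal centralizer \cite{Ar}. The elements of $\fz$ and the functions $\Delta_\lambda$ are cocycles in $C(\fD)$, and hence their fields act on $\mathsf H(M)$.

\sssec{}
Call an $\hh$-module \emph{$n$-Whittaker} if the action of $\on{Lie}(I^n_H)$, shifted by $-\chi$, integrates to $I^n_H$. A \emph{Whittaker vector} in such a module is a vector on which $\on{Lie}(I^n_H)$ acts by $\chi$. Since $I^n_H$ is pro-unipotent, a non-zero $n$-Whittaker module contains a non-zero Whittaker vector.

Let $\omega_n\in\Lambda$ be the non-zero vector, unique up to scalar, such that
\begin{equation}\label{e:omega}
b_{\alpha,k}\,\omega_n=0\ \text{ for } k\geq-n\hgt\alpha,\qquad
c^\alpha_k\,\omega_n=0\ \text{ for } k>n\hgt\alpha.
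\end{equation}
If $v$ is a Whittaker vector, then $v\otimes\omega_n$ is a cocycle.

\begin{thm}[{\cite[Sects.~4, 5, 7]{Ra}}]\label{t:Skryabin}
Let $n\geq1$.

\noindent{\em(a)} If $M$ is $n$-Whittaker, then $\mathsf H(M)$ is concentrated in the ghost degree of $\omega_n$. The functor $\mathsf H$, from $n$-Whittaker modules to modules over the vertex algebra $\fz\otimes\fz$, is exact and fully faithful.

\noindent{\em(b)} Let $M$ be induced from the character $\chi$ of $\on{Lie}(I^n_H)$, with generator $v_0$. Then the class of $v_0\otimes\omega_n$ generates $\mathsf H(M)$.
\end{thm}

Part (a) combines the affine Skryabin theorem with Theorem~\ref{t:Raskin}(b) and the Feigin--Frenkel identification of the critical $\mathcal W$-algebra with the center. The module $\mathsf H(M)$ in (b) is Raskin's generalized vacuum module, and the class is its vacuum vector.

\begin{lem}\label{l:nonzero}
If $v$ is a non-zero Whittaker vector in an $n$-Whittaker module $M$, then the class of $v\otimes\omega_n$ in $\mathsf H(M)$ is non-zero.
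\end{lem}

\begin{proof}
Consider the map from the induced module to $M$ that sends $v_0$ to $v$. By (a) it is non-zero on $\mathsf H$. By (b) it is therefore non-zero on the class of $v_0\otimes\omega_n$.
\end{proof}

\sssec{}
For a finite-dimensional $H$-module $E$, let $\BV^E=\on{Ind}_{\fh[\![t]\!]}^{\hh}(E)$ be the Weyl module.

\begin{thm}[{\cite[Theorem~2]{FG3}}]\label{t:Weyl}
If $E$ is irreducible, then the $\fz\otimes\fz$-module $H^0(C(\BV^E))$ is generated by the class of a highest weight vector of $E$.
\end{thm}

\section{Bi-Whittaker D-modules and opers}\label{s:opers}

In this section we show that a bi-Whittaker D-module is determined by the action of $\fz$ and the $\Delta_\lambda$ on its Drinfeld--Sokolov reduction.

\ssec{Statement}

\sssec{}
Let $\sB_n$ be the abelian category of $(I^n_H,\chi)$-equivariant coherent D-modules on $\fL(G)$. For $\CF\in\sB_n$, the $\fD$-module $\Gamma(\CF)$ is $n$-Whittaker.

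\begin{thm}\label{t:opers}
Let $n\geq2$ and $\CF_1,\CF_2\in\sB_n$. The functor $\mathsf H\circ\Gamma$ identifies $\Hom(\CF_1,\CF_2)$ with the space of linear maps
$$\mathsf H(\Gamma\CF_1)\to\mathsf H(\Gamma\CF_2)$$
that commute with the fields of $\fz$ and with all the fields $\Delta_\lambda(z)$.
\end{thm}

In particular, $\sB_n$ embeds fully faithfully into modules over the chiral universal centralizer. A relation of this kind is anticipated in \cite[Sect.~8.2]{Si}.

\sssec{}
Let $E\subset\CO(G)$ be a finite-dimensional $H$-submodule. By \eqref{e:primary}, we have a map of $\hh$-modules $\BV^E\to\fD$. We will deduce the theorem from the following.

\begin{prop}\label{p:key}
Let $n\geq2$, let $M_1,M_2$ be $n$-Whittaker $\fD$-modules, and let $f:M_1\to M_2$ be a map of $\hh$-modules. Suppose that $\mathsf H(f)$ commutes with the fields of all classes coming from $H^0(C(\BV^E))$. Then $f$ commutes with $a(z)$ for every $a\in E$.
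\end{prop}

\begin{proof}[Proof of Theorem~\ref{t:opers}]
Put $M_i=\Gamma(\CF_i)$, and let $g:\mathsf H(M_1)\to\mathsf H(M_2)$ be a linear map as in the statement. By Theorem~\ref{t:center}, it is a map of $\fz\otimes\fz$-modules. By Theorem~\ref{t:Skryabin}(a), we have $g=\mathsf H(f)$ for a unique map of $\hh$-modules $f$.

The classes in $H^0(C(\fD))$ whose fields commute with $g$ form a vertex subalgebra. It contains $\fz$ and each $\Delta_\lambda$. By Theorem~\ref{t:Weyl}, it contains the image of $H^0(C(\BV^{E_\lambda}))$ for every $\lambda$.

Proposition~\ref{p:key} now shows that $f$ commutes with $a(z)$ for all $a\in\CO(G)$. These fields and the currents generate $\fD$, so $f$ is a map of $\fD$-modules. By Theorem~\ref{t:CDO}, it comes from a unique map $\CF_1\to\CF_2$.
\end{proof}

\ssec{Completing a vector to a cocycle}

We adapt the construction of de Boer and Tjin \cite{dBT}, in the form given in \cite[Sect.~15.2]{FBZ}, to the Weyl module $\BV^E$.

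\sssec{}
The space $C(\BV^E)$ is graded by height, with $b_\alpha$ of height $\hgt\alpha$ and $c^\alpha$ of height $-\hgt\alpha$. It is also graded by energy: $E=E\otimes|0\rangle$ has energy $0$, and a mode with index $k$ changes the energy by $-k$. Define the \emph{weight} by
$$\wt=\text{energy}-\text{height}.$$
The operator $d_0$ preserves energy and height, while $d_1$ lowers each by $1$. So both preserve the weight.

\sssec{}
For $x\in\fb^-$, put
$$\hat x(z)=\sum_k\hat x_kz^{-k-1}:=x(z)+\sum_{\beta,\gamma}m^\gamma_{\beta}(x):\!b_\gamma(z)c^\beta(z)\!:\,,$$
where $m^\gamma_\beta(x)$ is the coefficient of the root vector $e_\gamma$ in $[x,e_\beta]$. We need the following standard relations from \cite[Sect.~15.2]{FBZ}.

\begin{itemize}
\item The $\hat x_k$ satisfy the relations of $\fb^-(\!(t)\!)$ up to central terms, and they normalize the span of the $c^\alpha_l$.
\item The commutators of $d_0$ with $\hat x(z)$ and with $c^\alpha(z)$ are normally ordered polynomials in fields of these two kinds and their derivatives.
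\item $[d_1,\hat x_k]=\pm\sum_\beta\chi_0([x,e_\beta])\,c^\beta_{k+1}$.
\end{itemize}

Let $C_-\subset C(\BV^E)$ be the subspace generated from $E$ by all the $\hat x_k$ and $c^\alpha_k$. For $a\in E$ we have $d_1a=0$ and $d_0a=\sum_\alpha c^\alpha_0(e_\alpha a)$. Hence $C_-$ is stable under $d_0$ and $d_1$.

It has a PBW basis of ordered monomials in the $\hat x_{-k}$ ($k\geq1$) and $c^\alpha_{-k}$ ($k\geq0$), applied to a basis of $E$. Each of these operators raises the weight by at least $1$. So the weights of $C_-$ are bounded below, and its weight spaces are finite-dimensional. Let $C^0_-$ be the part of ghost degree $0$.

\begin{lem}\label{l:cocycle}
Let $a\in E$ be homogeneous of height $h$. There is a cocycle $\tilde a\in C^0_-$ of weight $-h$ such that $\tilde a-a$ is a linear combination of vectors
$$\hat x^1_{-k_1}\cdots\hat x^p_{-k_p}a',\qquad k_i\geq1,\quad a'\in E,\quad \hgt a'>h.$$
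\end{lem}

\begin{proof}
The map $\fb^-\to\fn^*$, $x\mapsto\chi_0([x,-])$, is surjective because $\chi_0$ is principal nilpotent. For the PBW filtration, the associated graded of $(C_-,d_1)$ is therefore the tensor product of $E$ with the Koszul complex of a surjection from the span of the $\hat x_{-k}$ onto the span of the $c^\alpha_{1-k}$, $k\geq1$. Hence $(C_-,d_1)$ has no cohomology in positive degrees.

Put $a_0=a$. Inductively choose $a_{i+1}\in C^0_-$, of weight $-h$ and height $h+i+1$, with $d_1a_{i+1}=-d_0a_i$. This is possible because $d_1d_0a_i=-d_0d_1a_i=0$. The weight space is finite-dimensional, so $a_i=0$ for large $i$, and $\tilde a=\sum a_i$ is a cocycle.

For $i>0$, the vector $a_i$ has energy $i$, so each of its monomials contains at least one factor $\hat x_{-k}$. These factors raise the weight, which gives $-\hgt a'<-h$.
\end{proof}

\ssec{Proof of Proposition~\ref{p:key}}

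Suppose that $f$ fails to commute with some $a(z)$. We will find a leading coefficient of the commutator that is a Whittaker vector, and show that it survives in cohomology.

\sssec{Step 1: the commutator}
Write $Y_i(u,z)$ for the field of $u\in C(\BV^E)$ acting on $C(M_i)$, and put
$$\phi(u,z)=(f\otimes1)\,Y_1(u,z)-Y_2(u,z)\,(f\otimes1).$$
The map $f\otimes1$ commutes with the currents and the ghosts. So the Borcherds identity relating any field generated by these to $Y_i(u,z)$ holds also for $\phi(u,z)$. In particular,
\begin{equation}\label{e:phi primary}
[xt^k,\phi(a,z)]=z^k\phi(xa,z),\qquad x\in\fh,\ a\in E.
\end{equation}

Let $M_0\subset M_1$ be the common kernel of the $\phi(a,z)$, $a\in E$. By \eqref{e:phi primary}, it is an $\hh$-submodule. Put $\overline M=M_1/M_0$. We must show that $\overline M=0$.

The space $C(\BV^E)$ is generated from $E$ by modes of currents and ghosts, and these preserve $C(M_0)$. Hence every $\phi(u,z)$ kills $C(M_0)$, and gives a map $C(\overline M)\to C(M_2)(\!(z)\!)$.

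By Theorem~\ref{t:Skryabin}(a), the map $\mathsf H(M_1)\to\mathsf H(\overline M)$ is onto. So the hypothesis gives:
\begin{equation}\label{e:vanish}
\text{if $u$ is a cocycle of degree $0$, then $\phi(u,z)$ induces zero on $\mathsf H(\overline M)$.}
\end{equation}

\sssec{Step 2: a Whittaker vector in $M_2$}
Suppose that $\overline M\neq0$. Choose a non-zero Whittaker vector $v\in\overline M$, and put $w=v\otimes\omega_n$. For $u\in C^0_-$ homogeneous for the weight, define
$$o(u)=\on{ord}_z\bigl(\phi(u,z)w\bigr)+n\wt(u),$$
where the order of the zero series is $+\infty$.

Let $s$ be the minimum of $o(a)$ over homogeneous $a\in E$. It is finite by the definition of $\overline M$. Among the homogeneous $a$ with $o(a)=s$, choose one of maximal height $h$. Then
$$\phi(a,z)v=z^{s+nh}\,v'+(\text{higher powers of } z),\qquad 0\neq v'\in M_2.$$

We claim that $v'$ is a Whittaker vector. Let $xt^k\in\on{Lie}(I^n_H)$ with $x\in\fh_j$. By \eqref{e:phi primary},
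$$\bigl(xt^k-\chi(xt^k)\bigr)\,\phi(a,z)v=z^k\phi(xa,z)v.$$
The right side has order $(k+nj)+o(xa)+nh$. We use \eqref{e:In} to bound it.
\begin{itemize}
\item If $j>0$, then $k+nj\geq0$, and $o(xa)>s$ by the maximality of $h$.
\item If $j\leq0$, then $k+nj\geq n$ and $o(xa)\geq s$.
\end{itemize}
In both cases the order exceeds $s+nh$. Comparing coefficients of $z^{s+nh}$ proves the claim.

\sssec{Step 3: an estimate}
Let $x\in\fh_j$ with $j\leq0$, and put $m=n(1-j)$. We first check that
\begin{equation}\label{e:kills}
\hat x_l\,w=0\quad\text{for } l\geq m.
\end{equation}
The element $xt^l$ kills $v$, by \eqref{e:In}. The ghost part of $\hat x_l$ is a sum of terms $b_{\gamma,p}c^\beta_r$ with $p+r=l$ and $\hgt\gamma=\hgt\beta+j$. The two factors anticommute, as $l>0$. If neither killed $\omega_n$, then \eqref{e:omega} would give $l<-n\hgt\gamma+n\hgt\beta=-nj<m$. This proves \eqref{e:kills}.

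Now let $k\geq1$ and let $u\in C^0_-$ be homogeneous. Take the Borcherds identity for $\hat x(y)$ and $\phi(u,z)$ with the function $y^m(y-z)^{-k}$, and apply it to $w$. The term in which $\hat x(y)$ acts first vanishes by \eqref{e:kills}. What remains is
$$\sum_{i=0}^{m}\binom mi z^{m-i}\,\phi(\hat x_{i-k}u,z)w
=\sum_{i\geq0}\binom{-k}{i}(-z)^i\,\hat x_{m-k-i}\,\phi(u,z)w.$$
The right side has order at least that of $\phi(u,z)w$. Solve for the term with $i=0$ on the left, and use $\wt(\hat x_{i-k}u)=\wt(u)+k-j-i$. We obtain
\begin{equation}\label{e:estimate}
o(\hat x_{-k}u)\ \geq\ \min\Bigl\{\,o(u)+n(k-1),\ \ \min_{1\leq i\leq m}\bigl(o(\hat x_{i-k}u)+(n-1)i\bigr)\Bigr\}.
\end{equation}

The vectors $u$ and $\hat x_{i-k}u$ ($i\geq1$) lie in $C^0_-$ and have smaller weight than $\hat x_{-k}u$. So induction on the weight gives $o\geq s$ on all homogeneous elements of $C^0_-$. Since $n\geq2$, a second application of \eqref{e:estimate} gives
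\begin{equation}\label{e:strict}
o(u)>s\ \Longrightarrow\ o(\hat x_{-k}u)>s.
\end{equation}

\sssec{Step 4: conclusion}
Let $\tilde a$ be the cocycle attached to $a$ by Lemma~\ref{l:cocycle}. Every homogeneous $a'\in E$ with $\hgt a'>h$ has $o(a')>s$. By \eqref{e:strict}, we get $o(\tilde a-a)>s$.

Hence the coefficient of $z^{s+nh}$ in $\phi(\tilde a,z)w$ is $v'\otimes\omega_n$. Since $w$ is a cocycle, \eqref{e:vanish} says that this coefficient is exact. But $v'$ is a non-zero Whittaker vector, so this contradicts Lemma~\ref{l:nonzero}. Therefore $\overline M=0$.\qed

\section{Recovering the bi-Whittaker category from its heart}\label{s:heart}

In this section we show that the abelian categories $\sB_n$ determine $\bB$.

\ssec{Equivariance for unipotent groups}

\sssec{}\label{sss:efface}
Let $\bC_0$ be a small stable DG category with a bounded t-structure with heart $\mathsf A$. Call the t-structure \emph{effaceable} if every map $M\to M'[i]$, with $M,M'\in\mathsf A$ and $i>0$, becomes zero after precomposition with some surjection $\widetilde M\to M$ in $\mathsf A$.

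In that case $\bC_0\simeq D^b(\mathsf A)$, by \cite[Prop.~3.1.16]{BBD}. By the universal property of $D^b(\mathsf A)$ \cite[Sect.~7.4]{BCKW}, an isomorphism between the restrictions to $\mathsf A$ of two t-exact functors out of $\bC_0$ extends to $\bC_0$.

\sssec{}
Let a unipotent group $U$ act on a scheme $Y$ of finite type, and let $\psi$ be an additive character of $U$. Then $\Dmod(Y)^{U,\psi}$ is a full subcategory of $\Dmod(Y)$, and it is compactly generated \cite{DG}.

The equivariant coherent D-modules form a Serre subcategory $\sM_U$ of the coherent D-modules on $Y$. The compact objects of $\Dmod(Y)^{U,\psi}$ are the bounded complexes with cohomology in $\sM_U$.

\begin{prop}\label{p:unipotent}
The t-structure on the compact objects of $\Dmod(Y)^{U,\psi}$ is effaceable.
\end{prop}

\begin{proof}
We use induction on $\dim U$ and an argument of Artin--Rees type. For trivial $U$, the category $\Dmod(Y)^c$ is the bounded derived category of coherent D-modules \cite[Sect.~4.7]{GR}, and the claim follows.

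In general, write $U=U'\rtimes A$ with $A\simeq\mathbb G_a$. Let $\alpha:M\to M'[i]$, with $M,M'\in\sM_U$ and $i>0$. By induction, some surjection $P_0\to M$ in $\sM_{U'}$ kills $\alpha$.

Pull $P_0$ back along the action map $A\times Y\to Y$, and take the $\CO$-module direct image along the projection to $Y$. The result is a weakly $A$-equivariant D-module, and evaluation at $1\in A$ maps it onto $P_0$. It is $(U',\psi)$-equivariant because $A$ normalizes $(U',\psi)$. It is the union of its coherent $A$-stable D-submodules, and we choose one of these, $P$, that maps onto $P_0$.

A generator of $\on{Lie}(A)$ acts on $P$ in two ways: through the equivariant structure and as a vector field. Let $x$ be the difference, shifted by the constant for which $x=0$ expresses strong $(A,\psi)$-equivariance. Then $x$ is an $A$-equivariant D-module endomorphism of $P$. It has two properties.

\begin{itemize}
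\item[(i)] $P/x^jP\in\sM_U$ for all $j$. Indeed, $x$ is zero on each $x^lP/x^{l+1}P$.
\item[(ii)] For $M''\in\sM_U$ and all $j,r$, precomposition with $x$ is locally nilpotent on $\Hom(x^jP,M''[r])$. Indeed, $x^jP$ is compact and weakly equivariant, so this space is an algebraic representation of $A$. Its derivative is precomposition with $-x$.
\end{itemize}

By (ii), the surjection $P\to M$ factors through $P/x^jP$ for large $j$. Since $P$ is Noetherian, the kernels of the powers of $x$ stabilize, so we may also assume that $x$ is injective on $x^jP$.

The pullback of $\alpha$ to $P/x^jP$ vanishes on $P$. It is therefore the boundary of some $\beta\in\Hom(x^jP,M'[i-1])$. By (ii), we have $\beta\circ x^l=0$ for some $l$. As $x^l:x^jP\to x^{j+l}P$ is an isomorphism, $\beta$ vanishes on $x^{j+l}P$.

Hence $\alpha$ is killed by the surjection $P/x^{j+l}P\to M$, whose source lies in $\sM_U$ by (i).
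\end{proof}

\ssec{The heart of $\bB$}

\sssec{}
The functor $\Psi\circ\Gamma:\Dmod(\fL(G))\to\Vect$ is $(\fL(N_H),\chi)$-invariant. By Theorem~\ref{t:Raskin}(a), it factors as $\Phi\circ q$ for a unique functor
$$\Phi:\bB\to\Vect.$$

By Theorem~\ref{t:Raskin}(b), the functor $q$ embeds $\bB_n:=\Dmod(\fL(G))^{I^n_H,\chi}$ into $\bB$. Using Theorem~\ref{t:Skryabin}(a), we shift this embedding so that $\Phi$ sends $\sB_n$ to degree $0$. From now on we regard $\sB_n\subset\bB_n$ as full subcategories of $\bB$ in this way. On $\sB_n$ we have $\Phi=\mathsf H\circ\Gamma$, which is exact and faithful.

\begin{thm}\label{t:heart}
We have $\sB_n\subset\sB_{n+1}$. The union $\sB=\bigcup_n\sB_n$ is the heart of an effaceable t-structure on $\bB^c$, and
$$\bB\simeq\on{Ind}\bigl(D^b(\sB)\bigr).$$
\end{thm}

\begin{proof}
Choose a normal subgroup $K\subset I^n$ of finite codimension on which $\chi$ is trivial. Then $\fL(G)/K$ is a union of closed $I^n_H$-stable subschemes $Y$ of finite type, and $I^n_H$ acts on each through a finite-dimensional unipotent quotient.

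The category $\bB_n$ is the colimit of the corresponding equivariant categories along fully faithful t-exact direct images. So $\bB_n$ is compactly generated, and $\bB_n^c$ has a bounded t-structure with heart $\sB_n$. This t-structure is effaceable by Proposition~\ref{p:unipotent}.

By Theorem~\ref{t:Raskin}(b), $\bB$ is compactly generated and $\bB^c$ is the increasing union of the $\bB_n^c$. The functor $\Phi$ is t-exact on $\bB^c_{n}$ and kills no non-zero object of $\sB_n$. Hence $\sB_n$ consists exactly of the $b\in\bB^c_n$ for which $\Phi(b)$ lies in degree $0$.

It follows that $\sB_n\subset\sB_{n+1}$. So the t-structures on the $\bB_n^c$ combine to a bounded t-structure on $\bB^c$, which is effaceable because each of them is. The last assertion follows from Sect.~\ref{sss:efface}.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

We first construct an isomorphism $\Phi\circ\tau\simeq\Phi$, and then lift it to an isomorphism $\tau\simeq\on{Id}$.

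\ssec{The symmetry of $\Phi$}

\sssec{}
Applying \eqref{e:Gamma tau} twice gives, by Theorem~\ref{t:CDO}, an automorphism of the identity functor on coherent D-modules on $\fL(G)$. Such an automorphism is a scalar on each connected component. The map $\tau$ preserves each component, since $w_0$ acts trivially on $\pi_1(G)$. After rescaling \eqref{e:Gamma tau}, we may therefore assume that this automorphism is the identity.

The t-structure on $\Dmod(\fL(G))^c$ is effaceable, by the case of trivial $U$ in Proposition~\ref{p:unipotent}. Hence \eqref{e:Gamma tau} extends to an isomorphism $\Gamma\circ\tau\simeq\sigma^*\circ\Gamma$ of functors $\Dmod(\fL(G))\to\hh\on{-mod}$.

\sssec{}
The involution $\sigma$ preserves $\fn$ and $\chi$, and it acts on $\Lambda$ by exchanging the two sets of ghosts. For an $\hh$-module $M$, this gives an isomorphism of complexes
\begin{equation}\label{e:swap}
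\on{id}_M\otimes\,\sigma:C(\sigma^*M)\to C(M).
\end{equation}

Thus $\Psi\circ\sigma^*\simeq\Psi$, and so $\Psi\circ\Gamma\circ\tau\simeq\Psi\circ\Gamma$. Since $q$ is a quotient functor, this descends to an isomorphism of functors on $\bB$,
$$\varepsilon:\Phi\circ\tau\overset{\sim}\longrightarrow\Phi.$$
For $b\in\sB$ we have $\varepsilon_b\circ\varepsilon_{\tau b}=\on{id}$.

\ssec{Proof of Theorem~\ref{t:main}}

\sssec{}
The functor $\tau$ preserves each $\sB_n$. Let $b\in\sB$. By Theorem~\ref{t:heart}, we can choose $n\geq2$ with $b\in\sB_n$. Let $M$ be the corresponding $n$-Whittaker $\fD$-module.

By \eqref{e:Gamma tau}, the object $\tau b$ corresponds to $\tau^*M$, and $\varepsilon_b:\mathsf H(\tau^*M)\to\mathsf H(M)$ is induced by \eqref{e:swap}. If $u\in\fD$ is fixed by $\tau$, then $u(z)$ is the same operator on $\tau^*M$ as on $M$, so it commutes with \eqref{e:swap}.

This applies to $u\in\fz$ by Theorem~\ref{t:center}, and to $u=\Delta_\lambda$ by Lemma~\ref{l:minors}. Theorem~\ref{t:opers}, applied to $\varepsilon_b$ and its inverse, therefore gives an isomorphism
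$$\eta_b:\tau b\to b\qquad\text{with}\qquad\Phi(\eta_b)=\varepsilon_b.$$

\sssec{}
The functor $\Phi$ is faithful on $\sB$, and $\varepsilon$ is natural. Hence $\eta_b$ does not depend on the choice of $n$, is natural in $b$, and satisfies $\eta_b\circ\eta_{\tau b}=\on{id}$.

So $\eta$ is an isomorphism between the restrictions to $\sB$ of the t-exact functors $\tau$ and $\on{Id}$. By Theorem~\ref{t:heart} and Sect.~\ref{sss:efface}, it extends to $\bB^c$, and then by continuity to $\bB$.\qed

\ssec{Proof of Corollary~\ref{c:main}}

\sssec{}
For (a), use $\eta$ to transport the monoidal structure of $\tau:\bB\to\bB^{\on{rev}}$ from Sect.~\ref{sss:B} to the identity functor. Explicitly, $c_{a,b}$ is the composite
$$a\circledast b\xrightarrow{\ \eta_a^{-1}\circledast\,\eta_b^{-1}\ }\tau a\circledast\tau b\simeq\tau(b\circledast a)\xrightarrow{\ \eta_{b\circledast a}\ }b\circledast a.$$
The relation $\eta_b\circ\eta_{\tau b}=\on{id}$ extends from $\sB$ to $\bB$ by the same universal property. Since $\tau^2\simeq\on{Id}$ as monoidal functors, it gives $c_{b,a}\circ c_{a,b}\simeq\on{id}$.

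\sssec{}
For (b), the objects in question form the category $\bB_n$, which is closed under $\star$ in $\Dmod(\fL(G))$. The full embedding $\bB_n\hookrightarrow\bB$ commutes with $\tau$, so $\tau\simeq\on{Id}$ on $\bB_n$. Hence
$$\CF_1\star\CF_2\simeq\tau\CF_1\star\tau\CF_2\simeq\tau(\CF_2\star\CF_1)\simeq\CF_2\star\CF_1.$$
\qed

\end{document}
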